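\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Zs}{\mathbb{Z}_{(7)}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bt}{\mathbf{t}}
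\newcommand{\tw}{\operatorname{tw}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}

\title{Treewidth, pumping, and almost flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cheeger's finiteness theorem fails without a lower bound on volume, but one may hope that manifolds of bounded curvature and diameter are still assembled from finitely many pieces. We prove that they are not. In every sufficiently large dimension there are almost flat manifolds of unbounded treewidth, and no finite set of compact manifolds, glued by arbitrary homeomorphisms, produces them all. The same conclusions hold for manifolds with a bounded number of handles in every dimension at least six, and for simply connected manifolds with fixed homology groups in large dimensions. The main tool is a pumping argument, which shows that the cup products of spaces made from finitely many pieces can encode only finitely many points of an elliptic curve.
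\end{abstract}

\maketitle

\section{Introduction}

An infinite family of manifolds may still have a finite description: its members may all be obtained by gluing copies of a few fixed pieces. Lens spaces are the standard example, since each is a union of two solid tori. For triangulations, the corresponding notion is bounded \emph{treewidth}, which says that the simplices can be grouped into sets of bounded size arranged along a tree; see Definition~\ref{Def:Treewidth}. Many hard algorithmic problems become tractable on such triangulations~\cite{BurtonDowney}, so it is useful to know which bounds on the geometry or topology of a manifold guarantee that they exist.

Curvature is a natural candidate. By Cheeger's theorem~\cite{Cheeger}, there are only finitely many closed $n$-manifolds with given bounds on sectional curvature and diameter and a given positive lower bound on volume. If the volume is allowed to collapse then there are infinitely many, although their Betti numbers remain bounded~\cite{Gromov:Betti}. We ask whether finiteness survives for the pieces: do these manifolds have bounded treewidth, or can they be glued together from a finite list? The basic case is that of \emph{almost flat} manifolds~\cite{Gromov:AlmostFlat}, which admit metrics with $|\sec|\leq 1$ and arbitrarily small diameter.

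Say that a set of compact triangulated $n$-manifolds \emph{builds} a closed manifold $M$ if $M$ is obtained from finitely many copies of its members by identifying boundary components in pairs, using arbitrary homeomorphisms. Call a sequence of closed connected $n$-manifolds \emph{wide} if its treewidth tends to infinity, and every finite set builds only finitely many of its terms. Our main result answers both questions in the negative.

\begin{theorem}\label{Thm:Flat}
For every sufficiently large $n$, there is a wide sequence of almost flat $n$-manifolds.
\end{theorem}

The situation in dimension three is different. Husz\'ar and Spreer~\cite{HuszarSpreer:Small} showed that a closed orientable 3-manifold of Heegaard genus $g\geq 1$ has treewidth at most $4g-2$. Such a manifold is also built from two handlebodies. Thus a bound on the number of handles rules out a wide sequence. We show that this fails from dimension six on.

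\begin{theorem}\label{Thm:Handles}
For every $n\geq 6$, there is a wide sequence of smooth $n$-manifolds that have handle decompositions with a bounded number of handles.
\end{theorem}

The earlier lower bounds known to us all need the number of handles to grow. In dimension three, they come from Heegaard genus~\cite{HSW} or from the JSJ decomposition~\cite{HuszarSpreer:JSJ}. For $n\geq 4$, Freedman~\cite{Freedman} proved that no finite set builds all closed $n$-manifolds, by showing that a manifold with fundamental group $\ZZ^k$ needs a piece with first Betti number at least $k-1$. He observed that the same question for simply connected manifolds would require another method. In large dimensions we answer it with the homology held fixed.

\begin{theorem}\label{Thm:Simply}
For every sufficiently large $n$, there is a wide sequence of simply connected smooth $n$-manifolds that all have the same, torsion-free, integral homology groups.
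\end{theorem}

The obstruction in all three theorems depends only on homotopy type. It is also specific to decompositions along trees: for the related parameter twin-width, every triangulable manifold has a triangulation of width at most four~\cite{BonnetHuszar}. We have not tried to optimise the dimensions in Theorems~\ref{Thm:Flat} and~\ref{Thm:Simply}, and we do not settle dimensions four and five in Theorem~\ref{Thm:Handles}.

\subsection{Pumping and elliptic curves}

We define a class of \emph{admissible} complexes by conditions on cohomology modulo $7$. The cup products of an admissible complex $X$ in characteristic zero determine a point $P(X)$ on the elliptic curve $v^2=u^3-2$. Suppose $X$ is assembled from a long chain of pieces. Then some stretches of the chain can be repeated or deleted without losing admissibility. Under these operations, $P(X)$ varies as a rational function on a linear algebraic group. An elliptic curve admits no nonconstant rational map from a connected linear group, and this lets us shorten the chain without changing $P(X)$. The outcome is Theorem~\ref{Thm:Finite}: finitely many pieces give finitely many points. On the other hand, almost flat manifolds of a fixed dimension realise infinitely many points.

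The ingredients have precedents in other settings. The description of counting problems on tree decompositions by matrices comes from Courcelle~\cite{Courcelle} and Arnborg, Lagergren, and Seese~\cite{ALS}. Pumping in products of matrices goes back to Jacob~\cite{Jacob}. Our use of exterior powers and Zariski closures for products of constant rank follows Hrushovski, Ouaknine, Pouly, and Worrell~\cite{HOPW}; see also~\cite{ANSW}. Polynomial equations are encoded in representations of groups by Kapovich and Millson~\cite{KapovichMillson}, and an elliptic curve is encoded in a nilpotent group, for a different purpose, by du Sautoy~\cite{duSautoy}.

\subsection{Outline}
Section~\ref{Sec:Blocks} reduces both parts of wideness to one statement about assemblies of complexes. Section~\ref{Sec:Point} defines $P(X)$, and Section~\ref{Sec:Finite} proves the finiteness theorem. The almost flat examples are constructed in Section~\ref{Sec:Flat}, and the remaining examples in Section~\ref{Sec:Handles}.

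\section{Triangulations, blocks, and treewidth}\label{Sec:Blocks}

A \emph{triangulation} of a closed $n$-manifold expresses it as a finite set of $n$-simplices with their facets identified in pairs by affine maps. The \emph{dual graph} has a node for each $n$-simplex and an arc for each identification. We reserve the words node and arc for graphs and trees.

\begin{definition}\label{Def:Treewidth}
A \emph{tree decomposition} of a graph assigns to each node of a finite tree a set of nodes of the graph, called a \emph{bag}. The bags containing any given node must form a nonempty subtree, and the two ends of any arc must lie in a common bag. The \emph{treewidth} of the graph is the least $k$ such that some tree decomposition has all bags of size at most $k+1$. The treewidth $\tw(M)$ of a manifold is the least treewidth of the dual graph of a triangulation.
\end{definition}

By a \emph{complex} we mean a finite $\Delta$-complex, so the vertices of each simplex are ordered.

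\begin{definition}\label{Def:Assembly}
A \emph{block} is a complex with a finite list of subcomplexes, called \emph{ports}. Ports may overlap or be empty. An \emph{assembly} from a set of blocks is specified by a finite tree, a copy of a block for each node, and, for each arc, a homotopy equivalence between a port at one end and a port at the other. No port is used twice. The assembly is the union of the blocks and the mapping cylinders of these equivalences.
\end{definition}

By simplicial approximation, each mapping cylinder is homotopy equivalent, relative to its ends, to a complex containing the two ends as disjoint subcomplexes. We make such a replacement, and so regard assemblies as complexes.

\begin{lemma}\label{Lem:Wide}
Let $M_1,M_2,\dots$ be closed connected smooth $n$-manifolds with first Betti number zero. Suppose that, for each finite set of blocks, only finitely many $M_j$ are homotopy equivalent to assemblies from that set. Then the sequence is wide.
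\end{lemma}

\begin{proof}
Suppose a finite set of compact manifolds builds $M_j$. Take their components as blocks, with boundary components as ports. The graph recording the gluings is a tree, because $b_1(M_j)=0$. So $M_j$ is homotopy equivalent to an assembly from these blocks.

Now suppose $\tw(M_j)\leq k$. Take a triangulation and a tree decomposition with bags of size at most $k+1$. By repeating bags, we may assume the tree has degree at most three. For each node $p$ of the tree, let $X_p$ be the union of the closed simplices in its bag, viewed as a subcomplex of the second barycentric subdivision. Give it the ports $X_p\cap X_q$, for $q$ adjacent to $p$. These blocks belong to a finite set that depends only on $n$ and $k$.

The $n$-simplices containing a given point span a connected subgraph of the dual graph. Hence the nodes $p$ for which $X_p$ contains that point form a subtree. In particular, the block at a leaf meets the union of the other blocks exactly in its port. Induction on the size of the tree shows that $M_j$ is homotopy equivalent to the assembly with identity gluing maps. So only finitely many $M_j$ have treewidth at most $k$.
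\end{proof}

For a finite group $\Phi$, a \emph{$\Phi$-complex} is a complex with a free action of $\Phi$ on its simplices that commutes with the face maps. Blocks and assemblies of $\Phi$-complexes are defined as above, with invariant ports and equivariant homotopy equivalences.

\section{Cup products determine a point on an elliptic curve}\label{Sec:Point}

Throughout, we set
\[
R=\Zs[i],\qquad K=\QQ(i),\qquad \FF=R/7R .
\]
Here $\Zs$ is the ring of fractions with denominator prime to $7$. Thus $R$ is a discrete valuation ring with fraction field $K$, and $\FF$ is a field with $49$ elements.

\subsection{The curve and the group}

Let $E$ be the elliptic curve $v^2=u^3-2$. The point $(3,5)$ has infinite order by the Nagell--Lutz theorem, since its double has $u=129/100$. The curve has good reduction at $7$. Hence the set
\[
\calP=\{(u,v)\in E(\QQ) : u,v\in\Zs,\ (u,v)\equiv(3,5) \bmod 7\}
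\]
is infinite. Define
\[
G=\langle\, x,y,t \mid [t,xtx^{-1}]=[t,yty^{-1}]=1,\ (y^2ty^{-2})\,t^2=x^3tx^{-3}\,\rangle .
\]
Each $P=(u,v)\in\calP$ gives a homomorphism $\rho_P\colon G\to\GL_2(\Zs)$, by
\[
x\mapsto\begin{pmatrix}u&0\\0&1\end{pmatrix},\qquad
y\mapsto\begin{pmatrix}v&0\\0&1\end{pmatrix},\qquad
t\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\]

Fix a simplicial subdivision $D$ of the presentation complex of $G$, with vertices $1,\dots,r$. Every vertex and edge of $D$ lies in a triangle. We write edges as $ab$ and triangles as $abc$, with $a<b<c$.

A \emph{connection} over a field $\kk$ assigns an element $g_{ab}\in\PGL_2(\kk)$ to each edge, and we put $g_{ba}=g_{ab}^{-1}$. It is \emph{flat} if $g_{ab}g_{bc}=g_{ac}$ for every triangle. In that case, multiplying along loops gives a \emph{holonomy} homomorphism $G\to\PGL_2(\kk)$.

Fix a spanning tree of $D$, so that each edge determines an element of $G$. Applying $\rho_P$ gives matrices $g^P_{ab}\in\GL_2(\Zs)$, with $g^P_{ab}g^P_{bc}=g^P_{ac}$ on triangles and with holonomy $\rho_P$. Their reductions form a flat connection $\bar g$ over $\FF$ that does not depend on $P$.

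Given a connection $g$, let $W_{ab}(g)$ be the kernel of the map $\kk^2\otimes\kk^2\to\Sym^2\kk^2$ sending $\alpha\otimes\beta$ to $\alpha\cdot g_{ab}\beta$. It is a line spanned by a \emph{nondegenerate} tensor, meaning one whose matrix is invertible. Conversely, a nondegenerate tensor $w$ spans $W_{ab}(g)$ for a unique $g_{ab}$. This element is represented by a matrix whose entries are those of $w$, permuted and with signs. For a triangle $\sigma=abc$, let
\[
s^g_\sigma\colon(\kk^2)^{\otimes3}\to\Sym^3\kk^2,\qquad
\alpha\otimes\beta\otimes\gamma\mapsto\alpha\cdot g_{ab}\beta\cdot g_{ac}\gamma .
\]
For an edge $e$ of $\sigma$, write $\widetilde W_e\subset(\kk^2)^{\otimes 3}$ for the tensor product of $W_e(g)$ with the remaining factor.

\begin{lemma}\label{Lem:Linear}
The space $\ker s^g_\sigma$ has dimension four and equals $\widetilde W_{ab}+\widetilde W_{ac}$. It contains $\widetilde W_{bc}$ if and only if $g_{ab}g_{bc}=g_{ac}$. When this holds, for each edge $e$ of $\sigma$, the line $W_e(g)$ consists of all tensors whose product with the remaining factor lies in $\ker s^g_\sigma$.
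\end{lemma}

\begin{proof}
Change bases so that $g_{ab}=g_{ac}=1$. The first claim holds because the transpositions $(12)$ and $(13)$ generate the symmetric group. The symmetric algebra has no zero divisors, so a tensor in two of the factors has its product with the third in $\ker s^g_\sigma$ exactly when it vanishes in $\Sym^2\kk^2$. This gives the other claims.
\end{proof}

\subsection{Admissible complexes}

We treat two settings at once. In each, we choose a finite group $\Phi$ and, for every vertex $a$ of $D$, a degree $d_a$ and a character $\chi_a$ of $\Phi$:
\begin{itemize}
\item[(I)] $\Phi=(\ZZ/4)^r$, with $d_a=1$ and $\chi_a(f_1,\dots,f_r)=i^{f_a}$;
\item[(II)] $\Phi$ is trivial, and $d_a=2^a$.
\end{itemize}
For a simplex $\sigma$ of $D$, put $d_\sigma=\sum_{a\in\sigma}d_a$ and $\chi_\sigma=\prod_{a\in\sigma}\chi_a$.

Let $X$ be a $\Phi$-complex, and let $A$ be $R$, $K$, or $\FF$. Let $C^*_\sigma(A)$ consist of the $A$-valued cochains $\alpha$ on $X$ with $f^*\alpha=\chi_\sigma(f)\alpha$ for all $f\in\Phi$. It is a free module, with one basis element for each orbit of simplices. Since $|\Phi|$ is invertible in $A$, its cohomology is the $\chi_\sigma$-eigenspace of $H^*(X;A)$. We write $H_\sigma(A)$ for this eigenspace in degree $d_\sigma$, and $H^\pm_\sigma(A)$ for the eigenspace in degree $d_\sigma\pm1$. Cup products give maps
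\[
H_a\otimes H_b\to H_{ab},\qquad H_a\otimes H_b\otimes H_c\to H_{abc}.
\]

\begin{definition}\label{Def:Admissible}
A $\Phi$-complex is \emph{admissible} if the following hold.
\begin{enumerate}
\item For each vertex $a$, we have $\dim H_a(\FF)=2$ and $H_a^-(\FF)=H_a^+(\FF)=0$.
\item For each edge $e$, we have $\dim H_e(\FF)\leq3$. For each triangle $\sigma$, we have $H^-_\sigma(\FF)=0$.
\item There are bases of the spaces $H_a(\FF)$ in which, for each triangle $\sigma$, the kernel of the triple cup product is $\ker s^{\bar g}_\sigma$.
\end{enumerate}
\end{definition}

By universal coefficients, (1) and (2) have the following consequences. The module $H_a(R)$ is free of rank two, and $H_a(R)\otimes\FF=H_a(\FF)$. For each edge, $\dim H_e(K)\leq3$. For each triangle, $H_\sigma(R)$ is free, and $H_\sigma(R)\otimes\FF$ injects into $H_\sigma(\FF)$.

A \emph{frame} for an admissible complex consists of a basis of each $H_a(R)$ and, for each triangle $\sigma$, four $R$-linear functionals on $H_\sigma(R)$ whose composites with the triple product are independent modulo $7$. Frames exist, because by (3) the triple product has rank four modulo $7$. The \emph{table} $\tau$ of a frame lists the values of these functionals on the triple products of basis elements. It has $32$ entries in $R$ for each triangle.

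\begin{proposition}\label{Prop:Point}
Let $X$ be admissible, and choose a frame with table $\tau$.
\begin{enumerate}
\item There is a unique connection $g$ over $K$ such that each $W_{ab}(g)$ is the kernel of $H_a(K)\otimes H_b(K)\to H_{ab}(K)$. This connection is flat.
\item The holonomy of $t$ is represented by $1+\nu$, for a unique nonzero nilpotent matrix $\nu$. The holonomies of $x$ and $y$ conjugate $\nu$ to $u\nu$ and $v\nu$, where $(u,v)\in E(K)$.
\item There are polynomials $Q_0,Q_1,Q_2$ over $\ZZ$, depending only on $\tau$ modulo $7$, such that $Q_0(\tau)\neq0$, $u=Q_1(\tau)/Q_0(\tau)$, and $v=Q_2(\tau)/Q_0(\tau)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $e$ be an edge of a triangle $\sigma$. Take a tensor in the two factors of $e$, multiply it by each of the two basis elements of the third factor, and apply the four functionals. This is a linear map, given by an $8\times4$ matrix whose entries are entries of $\tau$.

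Modulo $7$, the common kernel of the four functionals is the kernel of the triple product. So by Definition~\ref{Def:Admissible}(3) and Lemma~\ref{Lem:Linear}, our matrix has rank three modulo $7$, and its kernel is $W_e(\bar g)$ in suitable bases. Its rank over $K$ is therefore at least three. On the other hand, the cup product for $e$ has nonzero kernel over $K$, since $\dim H_e(K)\leq 3$. By associativity and graded commutativity, that kernel is annihilated by our matrix. Hence the two kernels are the same line.

This line is spanned by the vector $w_e$ of signed $3\times3$ minors of any three rows that are independent modulo $7$. The reduction of $w_e$ is nondegenerate. So $w_e$ determines a matrix $g_e\in\GL_2(R)$, and the resulting connection reduces to $\bar g$ after a change of bases. For each triangle, all three spaces $\widetilde W_e$ lie in the common kernel of the four functionals, which has dimension four. By Lemma~\ref{Lem:Linear}, $g$ is flat. This proves (1).

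Let $\bx,\by,\bt\in\GL_2(R)$ be the products of the matrices $g_e$ along fixed loops representing $x,y,t$, using adjugates for edges traversed backwards. Modulo $7$ they agree, up to scalars and simultaneous conjugation, with $\rho_P(x),\rho_P(y),\rho_P(t)$. In particular, $\tr\bt$ is a unit, and the traceless matrix $\nu=2\bt/\tr\bt-1$ is nonzero modulo $7$.

The commutator of $\bt$ and $\bx\bt\bx^{-1}$ is a scalar matrix of determinant one. It is congruent to $1$ modulo $7$, so it equals $1$. Thus $\bx\nu\bx^{-1}$ is traceless and commutes with $\nu$, which forces $\bx\nu\bx^{-1}=u\nu$ for some $u\in R$. We have $u\equiv3$, so $u^2\neq1$, and taking determinants shows that $\nu$ is nilpotent. In the same way, $\by\nu\by^{-1}=v\nu$. The last relation of $G$ now says that $1+(v^2+2)\nu$ and $1+u^3\nu$ are proportional. Their traces agree, so $v^2+2=u^3$. This proves (2).

Finally, the entries of $\bx,\by,\bt$ are integer polynomials in $\tau$, and $u$ and $v$ can be read from any entry of $\nu$ that is a unit. The choices of rows and of this entry depend only on $\tau$ modulo $7$. This proves (3).
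\end{proof}

We write $P(X)=(u,v)$. Changing the bases conjugates the holonomy, so $P(X)$ does not depend on the frame. Both admissibility and $P(X)$ are invariant under equivariant homotopy equivalence.

The next lemma will be used to identify this point in examples. Let $\ell_1,\dots,\ell_4$ be the row vectors $(1,0),(1,1),(1,2),(1,3)$.

\begin{lemma}\label{Lem:Recognise}
Let $P\in\calP$, and let $X$ satisfy (1) and (2) of Definition~\ref{Def:Admissible}. Suppose each $H_a(R)$ is identified with $R^2$ so that, for each triangle $abc$ and each $\ell\in\{\ell_1,\dots,\ell_4\}$, some class $z\in H_{d_{abc}}(X;R)$ satisfies
\[
\langle\alpha\smile\beta\smile\gamma,z\rangle=(\ell\alpha)\,(\ell g^P_{ab}\beta)\,(\ell g^P_{ac}\gamma)
\]
for all $\alpha\in H_a(R)$, $\beta\in H_b(R)$, $\gamma\in H_c(R)$. Then $X$ is admissible and $P(X)=P$.
\end{lemma}

\begin{proof}
Work over either $\FF$ or $K$, with $g=g^P$. A binary cubic with four distinct projective zeros vanishes. Hence the kernel of the triple product for $\sigma$ lies in $\ker s^g_\sigma$. The cup product for an edge $e$ has nonzero kernel, so by Lemma~\ref{Lem:Linear} that kernel is $W_e(g)$. It follows that the kernel of the triple product is all of $\ker s^g_\sigma$. Over $\FF$, this gives admissibility. Over $K$, it shows that the connection in Proposition~\ref{Prop:Point} is $g^P$, whose holonomy is $\rho_P$.
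\end{proof}

\section{Finitely many blocks give finitely many points}\label{Sec:Finite}

This section proves the following, in either of the settings (I) and (II).

\begin{theorem}\label{Thm:Finite}
Given a finite set of blocks that are $\Phi$-complexes, the invariant $P$ takes only finitely many values on admissible assemblies from that set.
\end{theorem}

\subsection{Counting functions}

We view a $\Phi$-complex as a finite relational structure. Its elements are the simplices of dimension at most $1+\max_\sigma d_\sigma$, and its relations record dimensions, face maps, and the action of each element of $\Phi$. The omitted simplices do not affect admissibility or $P$.

A formula of \emph{counting monadic second-order logic} (CMSO) may quantify over elements and sets of elements, and may test the size of a set modulo a fixed integer. Properties expressed by such formulas are called \emph{definable}. A \emph{counting function} is a $\ZZ[i]$-linear combination of functions of the form
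\[
X\mapsto\#\{(S_1,\dots,S_l): \varphi(S_1,\dots,S_l)\text{ holds in }X\},
\]
where $\varphi$ is a CMSO formula and the $S_j$ are sets. We also allow $\varphi$ to have further free variables as parameters. Counting functions are closed under sums, products, complex conjugation, multiplication by the indicator of a definable property, and summation over a parameter.

\begin{lemma}\label{Lem:Counting}
Admissibility is definable. There are counting functions $f_0,f_1,f_2$ such that every admissible $X$ satisfies $f_0(X)\neq0$ and
\[
P(X)=\bigl(f_1(X)/f_0(X),\ f_2(X)/f_0(X)\bigr).
\]
\end{lemma}

\begin{proof}
An $\FF$-valued cochain is a partition into $49$ sets. The action of $\Phi$, the coboundary, and the Alexander--Whitney product are given by first-order formulas in these sets. All dimensions in Definition~\ref{Def:Admissible} are bounded, so admissibility is definable.

Now let $X$ be admissible. We first describe a frame by a bounded number of sets. Choose a representative of each orbit of simplices, giving bases for the modules $C^*_\sigma$. In these bases, each row of a coboundary matrix is a sum of terms, one for each face of the simplex indexing the row. Each term is a power of $i$ placed in a single column.

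For a vertex $a$, let $A_a$ be the matrix of $C_a^{d_a}\to C_a^{d_a+1}$. For a triangle $\sigma$, let $A_\sigma$ be the transpose of the matrix of $C_\sigma^{d_\sigma-1}\to C_\sigma^{d_\sigma}$. The kernel of $A_a$ consists of cocycles, and the kernel of $A_\sigma$ consists of functionals that vanish on coboundaries.

Each of these matrices $A$ has the same rank over $K$ as over $\FF$. Indeed, since $H_a^+(\FF)$ and $H^-_\sigma(\FF)$ vanish, the ranks over $\FF$ of the relevant coboundary map and an adjacent one add up to the dimension of the module between them. Over $K$, neither rank can be smaller and their sum cannot be larger.

For each $A$, choose sets of rows $I$ and columns $J$ giving a largest square submatrix $A[I,J]$ that is invertible modulo $7$. Choose also one term in the expansion of its determinant. This fixes a bijection between $I$ and $J$, and hence the sign of the determinant. For each column $e\notin J$, there is a unique $z_e\in\ker A$ supported on $J\cup\{e\}$ with $z_e(e)=1$. These vectors have entries in $R$, and they reduce to a basis of the kernel over $\FF$. So we can select two such columns for each $A_a$, and four for each $A_\sigma$, whose vectors give a frame.

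Call the totality of these choices a \emph{marking}. A term of a determinant is specified by choosing one face of each of the higher-dimensional simplices involved, and hence by a bounded number of sets. Thus a marking is a tuple of sets of fixed length. Being a marking is definable, as is the value of the table modulo $7$. To see this, quantify over $\FF$-valued vectors, and evaluate sums in $\FF$ by counting the terms of each value modulo $7$.

Next, $\det A[I,J]$ is a counting function with the marking as parameter. Each term in its expansion is a power of $i$, and the exponent is definable. The product of the entries is found by counting modulo $4$. The sign is the parity of the number of even cycles in the permutation comparing the term with the fixed bijection. Cycles are the minimal nonempty invariant sets, and this parity is found by choosing one element from each even cycle.

The same applies after replacing one column. By Cramer's rule, $z_e(s)\det A[I,J]$ is therefore a counting function with $s$ as a further parameter. Let $\delta\neq0$ be the product of all the determinants $\det A[I,J]$. An entry of the table $\tau$ is a sum, over representative simplices, of a power of $i$ times four coordinates of kernel vectors, one from each of $A_a,A_b,A_c,A_\sigma$. Hence the entries of $\delta\tau$ are counting functions.

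There are finitely many possibilities for $\tau$ modulo $7$. Let $m$ bound the degrees of all the polynomials in Proposition~\ref{Prop:Point}(3). Then $q_j=\delta^mQ_j(\tau)$ is a counting function of the marked complex. For every marking, $q_0\neq0$ and $P(X)=(q_1/q_0,q_2/q_0)$. We may therefore take $f_j=\sum q_j\overline{q_0}$, summed over all markings.
\end{proof}

We use the following form of the Feferman--Vaught theorem for CMSO~\cite{Courcelle,Makowsky}. Fix a bound on quantifier rank and on moduli, a number of named elements, and a number $l$ of free set variables. The \emph{type} of a structure with named elements and an $l$-tuple of subsets is the set of formulas within the bound that it satisfies. There are finitely many types. If two structures are glued along named elements, on which their tuples agree, then the type of the result is determined by the types of the two parts.

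For a $\Phi$-complex $Y$, a \emph{segment over $Y$} is a $\Phi$-complex containing two disjoint copies of $Y$, its top and bottom. Segments form a semigroup, where $CC'$ is obtained by gluing the bottom of $C$ to the top of $C'$. If $X^+$ and $X^-$ each contain a copy of $Y$, we form $X^+CX^-$ in the same way.

\begin{lemma}\label{Lem:Matrices}
For each $Y$, there are homomorphisms $\theta$ and $\mu$ from the semigroup of segments over $Y$, to a finite semigroup and to the $b\times b$ integer matrices for some $b$, with the following property. For any fixed $X^+$ and $X^-$, admissibility of $X^+CX^-$ depends only on $\theta(C)$, and each $f_j(X^+CX^-)$ is a linear function of $\mu(C)$.
\end{lemma}

\begin{proof}
Choose the bound to cover all formulas in Lemma~\ref{Lem:Counting}. By adding variables that are required to be empty, we may assume that the formulas in the $f_j$ all have $l$ free variables. Consider complexes containing one named copy of $Y$. Attaching $C$ along its bottom, and naming its top, induces a map on their types. Let $\theta(C)$ be this map.

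Next, consider the types realised by such complexes together with $l$-tuples of subsets. Each type includes the restriction of the tuple to $Y$. Let the $(p,q)$ entry of $\mu(C)$ be the number of $l$-tuples on $C$ that agree with type $q$ on the bottom and convert it to type $p$. Then $\mu$ is multiplicative. It sends the vector counting tuples on $X^-$ by type to the corresponding vector for $CX^-$. Finally, $f_j(X^+CX^-)$ is a linear function of the latter vector, with coefficients given by counting tuples on $X^+$.
\end{proof}

\subsection{Pumping}

Fix $Y$, and let $\theta$, $\mu$, and $b$ be as in Lemma~\ref{Lem:Matrices}. Call segments $B_1,\dots,B_s$ \emph{stable} if the $\theta(B_j)$ are all the same idempotent, and all nonempty products of the matrices $\mu(B_j)$, in any order and with repetitions, have the same rank.

\begin{lemma}\label{Lem:Ramsey}
For each $s$ there is $L$ such that, given segments $C_1,\dots,C_L$, there are indices $0\leq n_0<\dots<n_s\leq L$ for which the segments $B_j=C_{n_{j-1}+1}\cdots C_{n_j}$ are stable.
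\end{lemma}

\begin{proof}
For $p<q$, put $C_{pq}=C_{p+1}\cdots C_q$. By Ramsey's theorem, if $L$ is large then there is a large set of indices on which $\theta(C_{pq})$ and the rank $k$ of $\mu(C_{pq})$ are constant. The common value of $\theta$ is idempotent. On this set, the image $I_p$ of $\mu(C_{pq})$ depends only on $p$, and its kernel $J_q$ depends only on $q$. After discarding the first and last indices, we have $J_p\cap I_p=0$ for all $p$.

Represent $I_p$ and $J_p$ by nonzero elements $\iota_p\in\bigwedge^k\QQ^b$ and $\kappa_p\in\bigwedge^{b-k}\QQ^b$. The matrix with entries $\kappa_p\wedge\iota_q$ has rank at most $2^b$ and has no zero on its diagonal. Apply Ramsey's theorem again, colouring $p<q$ according to which of $\kappa_p\wedge\iota_q$ and $\kappa_q\wedge\iota_p$ vanish. We obtain a homogeneous set of more than $\max\{s,2^b\}$ indices. If either entry vanished on this set, the matrix restricted to it would be triangular and of rank greater than $2^b$. So $J_p\cap I_q=0$ for all $p,q$ in the set. Any $s+1$ of its elements give stable segments.
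\end{proof}

\begin{lemma}\label{Lem:Components}
There is a constant $c=c(b)$ such that, for $k\leq b$, the Zariski closure in $\GL_k(\CC)$ of a nonempty subsemigroup of $\GL_k(\QQ)$ is an algebraic group with at most $c$ components.
\end{lemma}

\begin{proof}
A nonempty closed subsemigroup of an algebraic group is a subgroup. Call the closure $H$, and its identity component $H^0$. The eigenvalues of an element $h$ of the semigroup lie in a number field of degree at most $k!$. The roots of unity in such a field have order dividing some $m$ that depends only on $k$. So the eigenvalues of $h^m$ generate a torsion-free group, and the Zariski closure of $\langle h^m\rangle$ is connected. Every component contains such an $h$, so $H/H^0$ has exponent dividing $m$.

Some finite subgroup of $H$ meets every component~\cite[Lemme~5.11]{BorelSerre}. By Jordan's theorem, it has an abelian subgroup of index bounded in terms of $k$. This subgroup is diagonalisable, so it is generated by at most $k$ elements. Its image in $H/H^0$ therefore has order at most $m^k$.
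\end{proof}

\begin{proposition}\label{Prop:Pumping}
Let $B_1,\dots,B_s$ be stable, with $s\geq 2$, and let $\calW$ be the set of words in these segments that begin with $B_1$ and end with $B_s$. Put $X(w)=X^+wX^-$, and suppose $X(w)$ is admissible for some $w\in\calW$. Then it is admissible for all $w\in\calW$, and the following hold.
\begin{enumerate}
\item The point $P(X(w))$ takes at most $c$ values on $\calW$.
\item If $s=2c+1$, then deleting some nonempty set of letters from $w_0=B_1\cdots B_s$ gives a word $w'\in\calW$ with $P(X(w'))=P(X(w_0))$.
\end{enumerate}
\end{proposition}

\begin{proof}
All the words have the same image under $\theta$, which gives admissibility. Let $k$ be the common rank. If $k=0$, then $\mu$, and hence $P$, is constant on $\calW$, and we are done. Otherwise, write $\mu(B_j)=U_jV_j$, with rational matrices of sizes $b\times k$ and $k\times b$. By stability, every $V_jU_{j'}$ is invertible. For $w=B_{j_1}\cdots B_{j_m}\in\calW$, put
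\[
h(w)=(V_{j_1}U_{j_2})\cdots(V_{j_{m-1}}U_{j_m})(V_sU_1)\in\GL_k(\QQ).
\]
Then $h$ is a homomorphism on $\calW$, and $\mu(w)=U_1h(w)(V_sU_1)^{-1}V_s$. So there are linear forms $\lambda_0,\lambda_1,\lambda_2$ with $f_j(X(w))=\lambda_j(h(w))$.

Let $H$ be the Zariski closure of $h(\calW)$. On each component of $H$, the points of $h(\calW)$ are dense, $\lambda_0$ is nonzero at them, and $(\lambda_1/\lambda_0,\lambda_2/\lambda_0)$ sends them to $E$. This pair therefore defines a rational map from the component to $E$. A connected linear algebraic group over $\CC$ is a rational variety, and $E$ has genus one, so the map is constant. Thus $P(X(w))$ depends only on the component containing $h(w)$. With Lemma~\ref{Lem:Components}, this proves (1).

For (2), let $w_j$ be obtained from $w_0$ by deleting $B_2,B_4,\dots,B_{2j}$, for $0\leq j\leq c$. There are $j<j'$ such that $h(w_j)$ and $h(w_{j'})$ lie in the same component. Let $w'$ be obtained from $w_0$ by deleting only $B_{2j+2},B_{2j+4},\dots,B_{2j'}$. Split all four words at the letter $B_{2j+1}$. The words $w_0$ and $w'$ have the same first part, as do $w_j$ and $w_{j'}$. The words $w_0$ and $w_j$ have the same second part, as do $w'$ and $w_{j'}$. Hence
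\[
h(w')=h(w_0)\,h(w_j)^{-1}h(w_{j'}),
\]
which lies in the component of $h(w_0)$.
\end{proof}

\subsection{Finiteness}

\begin{proof}[Proof of Theorem~\ref{Thm:Finite}]
We first bound the number of blocks. Let $X$ have the fewest blocks among admissible assemblies with a given value of $P$. Choose a root for its tree, so that each arc has an upper and a lower port. The tree has bounded degree. If it is large, it contains a long descending path, and many arcs on this path have as their lower port the same port $Y$ of the same block in our finite set.

Cutting at these ports gives $X=X^+C_1\cdots C_LX^-$, where each $C_j$ is a segment over $Y$ containing at least one block. Deleting any of the $C_j$ leaves an assembly. There are finitely many possibilities for $Y$. So if the tree is large enough, Lemma~\ref{Lem:Ramsey} applies with $s=2c+1$. Absorb the segments before $B_1$ and after $B_s$ into $X^+$ and $X^-$. Proposition~\ref{Prop:Pumping}(2) then gives an admissible assembly with fewer blocks and the same point, a contradiction.

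It remains to prove finiteness when the tree, blocks, and ports are fixed, and only the gluing maps vary. Colour the nodes alternately $+$ and $-$. Let $X^\pm$ be the disjoint union of the blocks of one colour, with a collar attached to each port in use, and let $Y^\pm$ be the disjoint union of the free ends of these collars. The gluing maps form an equivariant homotopy equivalence $\varphi\colon Y^-\to Y^+$.

Suppose $\varphi_0,\varphi_1,\dots$ give admissible assemblies with distinct points. Add the cylinder of $\varphi_0$ to $X^+$, and let $C_j$ be the cylinder of $\varphi_{j-1}^{-1}\varphi_j$, using a homotopy inverse. This is a segment over $Y^-$, and $X^+C_1\cdots C_jX^-$ is equivariantly homotopy equivalent to the assembly for $\varphi_j$.

Apply Lemma~\ref{Lem:Ramsey} with $s=c+1$. Let $B'$ be the cylinder of a homotopy inverse of the map represented by $B_s$. Replace $X^+$ by $X^+C_1\cdots C_{n_0}$, and $X^-$ by $B'X^-$. For $1\leq j\leq s$, the word $B_1\cdots B_jB_s$ lies in $\calW$, and it gives the assembly for $\varphi_{n_j}$ up to equivariant homotopy equivalence. These words give $c+1$ distinct points, contradicting Proposition~\ref{Prop:Pumping}(1).
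\end{proof}

\begin{corollary}\label{Cor:Criterion}
For each $P\in\calP$, let $M_P$ be a closed connected smooth $n$-manifold with $b_1(M_P)=0$. Suppose $M_P$ has a regular cover $X_P$, with group $\Phi$, that is admissible and has $P(X_P)=P$. Then the $M_P$, in any order, form a wide sequence.
\end{corollary}

\begin{proof}
Fix a finite set of blocks. Each has finitely many principal $\Phi$-covers up to isomorphism. If $M_P$ is homotopy equivalent to an assembly from the set, then $X_P$ is equivariantly homotopy equivalent to an assembly from these covers. By Theorem~\ref{Thm:Finite}, this happens for only finitely many $P$. Now apply Lemma~\ref{Lem:Wide}.
\end{proof}

\section{Curvature and diameter do not bound treewidth}\label{Sec:Flat}

In this section we work in setting (I). Fix $P\in\calP$, and write $g_{ab}$ for $g^P_{ab}$. We construct a nilmanifold with an action of $\Phi$ and the required cohomology, and then multiply by a flat manifold to make the action free.

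\subsection{A nilmanifold}

We define a Lie algebra $\frn=\bigoplus_\sigma\frn_\sigma$ over $\Zs$, with one summand for each simplex of $D$. It is graded by $\ZZ^r$, where the degree of $\frn_\sigma$ is the indicator vector $1_\sigma$. Any bracket whose degree is not of this form is zero.

For a vertex, let $\frn_a$ be the module of row vectors $\Zs^2$. For an edge, let $\frn_{ab}=\Zs$, with bracket
\[
[\ell,\ell']=\det(\ell g_{ab},\ell'),\qquad \ell\in\frn_a,\ \ell'\in\frn_b.
\]
For a triangle, let $\frn_{abc}$ be the cokernel of
\begin{align*}
\frn_a\otimes\frn_b\otimes\frn_c&\to(\frn_{ab}\otimes\frn_c)\oplus(\frn_{bc}\otimes\frn_a)\oplus(\frn_{ac}\otimes\frn_b),\\
\ell\otimes\ell'\otimes\ell''&\mapsto\bigl([\ell,\ell']\otimes\ell'',\ [\ell',\ell'']\otimes\ell,\ [\ell'',\ell]\otimes\ell'\bigr).
\end{align*}
The brackets into $\frn_{abc}$ are given by the quotient map, so the Jacobi identity holds.

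Since $g_{ab}g_{bc}=g_{ac}$, we can change bases and rescale by units so that the displayed map becomes
\[
\ell\otimes\ell'\otimes\ell''\mapsto\bigl(\det(\ell,\ell')\ell'',\ \det(\ell',\ell'')\ell,\ \det(\ell'',\ell)\ell'\bigr).
\]
Its image is the set of triples with sum zero. So $\frn_{abc}$ is free of rank two. Thus $\frn$ is a free module whose rank does not depend on $P$. It is nilpotent of class three and is generated by the $\frn_a$.

Let $\frg=\frn\otimes R$, regarded as a Lie algebra over $\Zs$. The group $\Phi$ acts on it by automorphisms, with $f$ multiplying $\frn_\sigma\otimes R$ by $\chi_\sigma(f)$.

Recall that a group is \emph{$7$-local} if taking $m$-th powers is bijective for all $m$ prime to $7$. By Lazard's correspondence~\cite{Lazard}, the Baker--Campbell--Hausdorff formula gives an equivalence between nilpotent Lie algebras over $\Zs$ and $7$-local nilpotent groups, both of class at most six, preserving underlying sets. Let $\calG$ be the group corresponding to $\frg$, and let $\Gamma$ be the subgroup generated by the $\Phi$-orbit of a basis.

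The elements of $\calG$ with a power in $\Gamma$ of exponent prime to $7$ form a $7$-local subgroup. This is a subalgebra containing a basis, so it is all of $\calG$. Hence $\calG$ is the $7$-localisation of $\Gamma$, and the two groups have the same cohomology with coefficients in $\FF_7$~\cite{HMR}. The group $\Gamma$ is finitely generated and torsion-free, and is a lattice in the simply connected Lie group with Lie algebra $\frg\otimes\RR$. Let $N_P$ be the quotient nilmanifold. It carries an action of $\Phi$, and its dimension does not depend on $P$.

\begin{lemma}\label{Lem:Nil}
The $\chi_a$-eigenspace of $H^1(N_P;\FF)$ has dimension two. The $\chi_\sigma$-eigenspace of $H^2(N_P;\FF)$ has dimension three if $\sigma$ is an edge, and is zero if $\sigma$ is a vertex or a triangle.
\end{lemma}

\begin{proof}
Cohomology in degrees one and two with coefficients in $\FF_7$ classifies homomorphisms to $\ZZ/7$ and central extensions by $\ZZ/7$. Such an extension of $\calG$ is $7$-local of class at most four. Lazard's correspondence therefore identifies these cohomology groups, equivariantly, with those of the Lie algebra $\frg$. As $\frg$ is a free module, we may compute with the Chevalley--Eilenberg complex of $\frg\otimes\FF$.

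We have $\frg\otimes\FF=\frn_\FF\oplus\frn_\FF$, where $\frn_\FF=\frn\otimes\FF$. The group $\Phi$ acts by the characters $\chi_\sigma$ on the first summand and by their inverses on the second. Give the second summand the negative of the usual grading. The degree of a homogeneous $1$-cochain or $2$-cochain then has entries between $-2$ and $2$. So it is congruent to $1_\sigma$ modulo $4$ only if it equals $1_\sigma$.

The space $H^1(\frn_\FF)$ is dual to the sum of the vertex summands, which gives the first claim. In the K\"unneth formula for $H^2$, the mixed terms have degrees $1_a-1_b$, and the terms from the second summand have no positive entry. So the eigenspace we want is the part of $H^2(\frn_\FF)$ of degree $1_\sigma$.

We compute the dual homology group. For a vertex, there are no $2$-chains. For an edge, it is the kernel of the bracket $\FF^2\otimes\FF^2\to\FF$, which has dimension three. For a triangle, the $2$-cycles are exactly the boundaries, by the definition of $\frn_{abc}$ as a cokernel.
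\end{proof}

\subsection{Making the action free}

\begin{lemma}\label{Lem:Flat}
In every sufficiently large dimension, there is a closed connected flat manifold $F$ with a free isometric action of $\Phi$, such that $H^1(F;\FF)=0$ and $\Phi$ acts trivially on $H^2(F;\FF)$.
\end{lemma}

\begin{proof}
All cohomology here has coefficients in $\FF$. The Hantzsche--Wendt manifold is the quotient of a flat torus $T^3$ by a free action of $V=(\ZZ/2)^2$ that fixes no nonzero class in $H^1$. View $V$ as the subgroup of elements of order at most two in $V'=\ZZ/8\times\ZZ/2$. Then $V'$ acts isometrically on the space of $V$-equivariant maps $V'\to T^3$. This space is $(T^3)^4$, with $V$ acting diagonally. The action of $V'$ is free, because each nontrivial subgroup meets $V$ nontrivially. So $F_0=(T^3)^4/V$ has $H^1=0$ and a free action of $V'/V\cong\ZZ/4$.

Let $F_1$ be the quotient of $F_0\times F_0$ by the diagonal action of $\ZZ/4$. Then $H^1(F_1)=0$, and $H^2(F_1)$ is a sum of two copies of the invariant part of $H^2(F_0)$. The action of $\ZZ/4$ on the first factor descends to a free action on $F_1$, which is trivial on $H^2(F_1)$.

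Finally, take $F=F_1^r\times(T^j/V)$ for any $j\geq3$. Here $V$ acts on $T^3$ as before, and on each extra circle by a reflection through a surjection $V\to\ZZ/2$. The group $\Phi=(\ZZ/4)^r$ acts on $F_1^r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Flat}]
For $n$ sufficiently large, choose $F$ as in Lemma~\ref{Lem:Flat} with $\dim N_P+\dim F=n$. Put $X_P=N_P\times F$ and $M_P=X_P/\Phi$, using the diagonal action.

First, $M_P$ is almost flat. Choose a $\Phi$-invariant inner product on $\frg\otimes\RR$ in which the graded pieces are orthogonal. For $0<\lambda<1$, consider the automorphism that multiplies the piece for a simplex with $j$ vertices by $\lambda^j$. Pulling back by it gives a $\Phi$-invariant metric on $N_P$ that is locally isometric to the original one, with all lengths multiplied by at most $\lambda$. Scale $F$ by $\lambda$ as well. The resulting metrics on $M_P$ have bounded curvature, and their diameters tend to zero with $\lambda$.

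We have $b_1(M_P)=0$, since $b_1(F)=0$ and $(2,\dots,2)\in\Phi$ acts as $-1$ on $H^1(N_P;\QQ)$. The characters $\chi_\sigma$ are nontrivial. So Lemmas~\ref{Lem:Nil} and~\ref{Lem:Flat} and the K\"unneth formula give conditions (1) and (2) of Definition~\ref{Def:Admissible} for $X_P$.

The module $H_a(R)$ consists of the $R$-linear functionals on $\frn_a\otimes R$, extended by zero on the other summands and restricted to $\Gamma$. We identify it with the column vectors $R^2$. Let $abc$ be a triangle and let $\ell\in\{\ell_1,\dots,\ell_4\}$. The elements $\ell\in\frn_a$, $\ell g_{ab}\in\frn_b$, and $\ell g_{ac}\in\frn_c$ commute. After multiplication by some $m$ prime to $7$ they lie in $\Gamma$, and so define a map $T^3\to X_P$. The value of $\alpha\smile\beta\smile\gamma$ on this torus is
\[
m^3(\ell\alpha)(\ell g_{ab}\beta)(\ell g_{ac}\gamma).
\]
Since $m$ is a unit in $R$, Lemma~\ref{Lem:Recognise} shows that $X_P$ is admissible, with $P(X_P)=P$. Corollary~\ref{Cor:Criterion} completes the proof.
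\end{proof}

\section{Handles do not bound treewidth}\label{Sec:Handles}

Both remaining theorems use a standard thickening~\cite{Wall}. Let $Z$ be a finite connected CW complex of dimension at most $q$, where $q\geq3$, and let $n\geq2q$. There is a compact parallelisable $n$-manifold $W\simeq Z$ with one $j$-handle for each $j$-cell. In this range, general position embeds the successive attaching spheres in the boundary, and their normal bundles can be framed compatibly with the parallelisation.

The double $DW=\partial(W\times[0,1])$ has twice as many handles as $W$. It retracts onto $W$, so the map $DW\to Z$ is onto in homology, also after passing to covers. This map is $(n-q)$-connected, because $W\times[0,1]$ is obtained from its boundary by attaching handles of index at least $n+1-q$.

\begin{proof}[Proof of Theorem~\ref{Thm:Handles}]
Take the manifolds $M_P$ of Section~\ref{Sec:Flat}, in one fixed dimension. Each fibres over the fixed manifold $F/\Phi$, and the fibre $N_P$ is an iterated circle bundle. The total space of a bundle is homotopy equivalent to a CW complex with one cell for each pair of cells of the base and fibre. So $M_P$ is homotopy equivalent to a CW complex with a number of cells independent of $P$.

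Let $Z$ be the $3$-skeleton of this complex, and form $DW$ in dimension $n\geq6$. It has a bounded number of handles. The map $DW\to M_P$ is $3$-connected. Thus $b_1(DW)=0$, and the induced map of $\Phi$-covers is an isomorphism on cohomology in degrees at most two and is onto on $H_3$. The hypotheses of Lemma~\ref{Lem:Recognise} therefore pass from $X_P$ to the cover of $DW$, and Corollary~\ref{Cor:Criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Simply}]
We work in setting (II), where the numbers $d_\sigma$ are even and distinct. Fix $P\in\calP$. We construct a simply connected CW complex $Z_P$ in three steps.

Start with a wedge of spheres, two of dimension $d_a$ for each vertex $a$. Identify the subgroup of $\pi_{d_a}$ that these two spheres generate with the row vectors $\ZZ^2$.

For each edge $ab$, the map $\ZZ^2\otimes\ZZ^2\to\QQ$ given by $\ell\otimes\ell'\mapsto\det(\ell g^P_{ab},\ell')$ has kernel of rank three. Choose a basis of the kernel, and attach three cells of dimension $d_{ab}$ along the corresponding sums of Whitehead products.

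For each triangle $abc$ and each $\ell\in\{\ell_1,\dots,\ell_4\}$, choose $m$ prime to $7$ so that $m\ell$, $m\ell g^P_{ab}$, and $m\ell g^P_{ac}$ are integral. They define a map from $S^{d_a}\vee S^{d_b}\vee S^{d_c}$. Their pairwise Whitehead products now vanish, so the map extends over all cells of $S^{d_a}\times S^{d_b}\times S^{d_c}$ except the top one. Attach a cell of dimension $d_{abc}$ so that it extends over the whole product.

All cells of $Z_P$ have even dimension. Apart from the base point, there are two, three, or four cells of dimension $d_\sigma$, according as $\sigma$ is a vertex, edge, or triangle. So its homology is free and independent of $P$, and conditions (1) and (2) of Definition~\ref{Def:Admissible} hold. Give $H_a(R)$ the basis dual to the two spheres. The images of the fundamental classes of the triple products, divided by $m^3$, are the classes required in Lemma~\ref{Lem:Recognise}.

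Let $q=\max_\sigma d_\sigma$, and form $DW$ from $Z_P$ in dimension $n\geq2q+1$. It is simply connected, and it has the same homology and cohomology as $Z_P$ in degrees at most $q$. By Lemma~\ref{Lem:Recognise}, it is admissible with invariant $P$. By the retraction and Lefschetz duality,
\[
H_j(DW;\ZZ)\cong H_j(Z_P;\ZZ)\oplus H^{n-j}(Z_P;\ZZ),
\]
which is free and independent of $P$. Corollary~\ref{Cor:Criterion} now gives the result.
\end{proof}

\begin{remark}
The manifolds in Theorem~\ref{Thm:Flat} have infinite fundamental group, and we have no curvature control on those in Theorem~\ref{Thm:Simply}. We do not know whether simply connected $n$-manifolds of bounded curvature and diameter have bounded treewidth.
\end{remark}

\end{document}
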